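\documentclass{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\schi}{s\chi}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\conv}{conv}

\begin{document}

\title{Strong coloring with $2\Delta + O(1)$ colors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Strong coloring is one of the basic problems in which many permutations must be chosen so as to avoid local conflicts. The Strong Coloring Conjecture asserts that a graph of maximum degree $\Delta$ has strong chromatic number at most $2\Delta$, which would be best possible. The Lov\'{a}sz Local Lemma for permutations gives $(256/27)\Delta$, and the best published bound, due to Haxell, is $(11/4+o(1))\Delta$. We prove the conjecture up to an additive constant: the strong chromatic number is at most $2\Delta + C$, where $C$ is absolute. More generally, it is at most $C + \max_{uv \in E} (d(u)+d(v))$. This is tight, apart from $C$, for every complete bipartite graph.

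The main step is a splitting lemma. It cuts a strong coloring problem into three smaller ones of prescribed sizes, and loses only an additive constant in a suitable notion of degeneracy. By the three-primes theorem, each size can be taken to be one less than a prime. We solve the smaller problems by a polynomial argument in positive characteristic.
\end{abstract}

\maketitle

\section{Introduction}
The lopsided Lov\'{a}sz Local Lemma (LLL) is the standard tool for finding permutations that avoid a sparse family of bad-events, and Harris \& Srinivasan \cite{hs} made it algorithmic in this setting. Its applications typically have the right order of magnitude but miss the true threshold by a constant factor. One of the applications in \cite{hs} is the strong chromatic number, introduced by Alon and by Fellows \cite{alon,fellows}. For this problem the threshold has long been conjectured, but no general method has come close to it. We determine it up to an additive constant.

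\subsection{Strong colorings and permutations}
Suppose that the vertices of a finite simple graph $G = (V,E)$ are partitioned into \emph{blocks} of size at most $k$. A \emph{strong $k$-coloring} is a proper coloring of $G$ with $k$ colors in which no color is repeated within a block. After adding isolated vertices, we may assume that all blocks have size exactly $k$. A strong coloring is then a choice of one permutation of the colors for each block, such that no edge is monochromatic. Equivalently, it is a partition of $V$ into $k$ \emph{independent transversals}, that is, independent sets meeting each block exactly once.

The \emph{strong chromatic number} $\schi(G)$ is the least $s$ such that a strong $k$-coloring exists for every $k \geq s$ and every partition into blocks of size at most $k$. We write $d(v)$ for the degree of $v$ in $G$, and $\Delta$ for the maximum degree. The \emph{Ore-degree} of $G$ is
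$$
\theta(G) = \max_{uv \in E} \bigl( d(u) + d(v) \bigr) \leq 2 \Delta,
$$
where we set $\theta(G) = 0$ if there are no edges.

If the two sides of $K_{a,b}$ are taken as two blocks, then all $a+b$ vertices need distinct colors. Hence $\schi(K_{a,b}) \geq a+b$, and in particular $\schi(K_{\Delta,\Delta}) \geq 2\Delta$. The \emph{Strong Coloring Conjecture} (see \cite{abz}) states that $\schi(G) \leq 2\Delta$ for every graph with $\Delta \geq 1$. Our main result is the following.

\begin{theorem}
\label{main-thm}
There is an absolute constant $C$ such that every graph $G$ satisfies
$$
\schi(G) \leq \theta(G) + C.
$$
In particular, $\schi(G) \leq 2\Delta + C$.
\end{theorem}

\smallskip \noindent \textbf{Remark:} We do not prove the conjecture itself, which corresponds to $C = 0$. The splitting step of our proof costs $2.4 \cdot 10^{10}$. The constant $C$ must also exceed the threshold in Theorem~\ref{primes-thm}, which we have not computed. The proof does not give an efficient algorithm.

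\smallskip
The plan is to divide the $k$ colors into three palettes, and to divide every block in the same proportions. The three resulting problems can be solved separately. We will show algebraically that each one has a solution, provided that its palette size is one less than a prime and its graph is sparse enough.

The main difficulty is the division of the vertices. A random division controls degrees only to within about $\sqrt{\Delta}$, whereas we can afford an error of $O(1)$. We get around this by not controlling the degrees at all. We ask only that the edges of each part can be deleted in an order in which every edge has a small degree-sum \emph{when it is deleted}. A vertex which has already lost $j$ edges can tolerate an error proportional to $j$. With a suitable order, these tolerances are square-summable around every vertex, and vector balancing can then meet all of them at once.

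\subsection{Comparison with earlier work}
Alon \cite{alon} proved that $\schi(G) = O(\Delta)$, by repeatedly splitting the problem with the LLL. Haxell improved this to $3\Delta - 1$ \cite{haxell2004} and later to $(11/4+o(1))\Delta$ \cite{haxell2008}. To our knowledge, the latter is the best published bound for general graphs. On the algorithmic side, \cite{hs} gives a sequential algorithm for blocks of size $5\Delta$ and an RNC algorithm for size $(256/27+\epsilon)\Delta$. Graf, Harris \& Haxell \cite{ghh} reach $(3+\epsilon)\Delta$ in randomized polynomial time.

The value $2\Delta$ has been attained for relaxations and special cases. It suffices for a single independent transversal \cite{haxell2001}, and for fractional strong coloring \cite{abz}. Axenovich \& Martin \cite{am} proved the conjecture when $\Delta \geq |V|/6$. Lo \& Sanhueza-Matamala \cite{ls} obtained $(2+o(1))\Delta$ when $\Delta$ is linear in $|V|$. Theorem~\ref{main-thm} needs no relation between $\Delta$ and $|V|$.

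Our proof uses several existing ideas.
\begin{enumerate}
\item The graph polynomial was developed as a coloring tool by Alon \& Tarsi \cite{at}. Fleischner \& Stiebitz \cite{fs} applied it to strong colorings of cycles. Signed counts modulo $p$, for problems of order $p \pm 1$, appear in the work of Drisko \cite{drisko} and Glynn \cite{glynn} on Latin squares.
\item The calculation in Section~\ref{prime-sec} is modeled on the fusion rules for $SL_2$ in characteristic $p$ \cite{gk}, although it uses no representation theory.
\item We need the Koml\'{o}s conjecture on vector balancing. It was recently proved by Guo, Fang \& Lu \cite{gfl}, and the proof was simplified by Karingula \& Lovett \cite{kl}. Since these are recent preprints, we reproduce the simplified argument in Appendix~\ref{komlos-sec}. That appendix is not our work.
\item Rounding by binary digits is from \cite{lsv}. Our vertex order is the maximum cardinality search of Tarjan \& Yannakakis \cite{ty}.
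\end{enumerate}

\subsection{Outline}
In Section~\ref{peel-sec} we define peelable graphs and state the two key lemmas. Section~\ref{prime-sec} proves the first of these, which colors peelable graphs with $p-1$ colors. Section~\ref{round-sec} adapts vector balancing so that it respects the blocks exactly. Section~\ref{split-sec} uses this to prove the second key lemma, the Splitting Lemma. In Section~\ref{main-sec} we combine the two lemmas to prove Theorem~\ref{main-thm}, and give two applications. Section~\ref{conclusion-sec} discusses what remains open.

\section{Peelable graphs}
\label{peel-sec}
The two halves of the proof are linked by the following notion.

\begin{definition}[Peelable graphs]
A graph $H$ is \emph{$t$-peelable} if its edges can be deleted one at a time so that, immediately before an edge $uv$ is deleted, the current degrees of $u$ and $v$ have sum at most $t$.
\end{definition}

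Every graph $H$ is $\theta(H)$-peelable, using any order. The converse is far from true, since an edge with a large degree-sum can wait until many of the edges next to it are gone.

\begin{lemma}[Prime Coloring Lemma]
\label{prime-lemma}
Let $p$ be an odd prime and let $k = p-1$. If $H$ is $k$-peelable and its vertices are partitioned into blocks of size $k$, then $H$ has a strong $k$-coloring.
\end{lemma}

This lemma loses nothing, but it applies only to special values of $k$. Since the gaps between primes are unbounded, moving to a nearby prime cannot give Theorem~\ref{main-thm}. The next lemma lets us use several primes together.

Suppose that the blocks have size $k = k_1 + k_2 + k_3$, where the $k_i$ are positive integers. We write $\alpha_i = k_i/k$. We call a partition $V = V_1 \sqcup V_2 \sqcup V_3$ \emph{balanced} if $|B \cap V_i| = k_i$ for every block $B$ and every $i$. Throughout the paper we set
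$$
M = 3 \cdot 10^9.
$$

\begin{lemma}[Splitting Lemma]
\label{split-lemma}
Suppose that $\alpha_1, \alpha_2, \alpha_3 \geq 1/4$. Then, for every graph $G$ and every partition of its vertices into blocks of size $k$, there is a balanced partition such that $G[V_i]$ is $(\alpha_i \theta(G) + 2M)$-peelable for $i = 1,2,3$.
\end{lemma}

The proofs of these two lemmas are independent of each other.

\section{Coloring with $p-1$ colors}
\label{prime-sec}
In this section we fix an odd prime $p$ and set $k = p-1$. All polynomials have coefficients in $\F_p$. There is one variable $x_v$ for each vertex $v$ of $H$. In any polynomial ring, $D$ denotes the sum of the partial derivatives with respect to all the variables. These derivatives commute, and the $p$th power of each one is zero. Hence
$$
D^p = 0.
$$
Also, $D$ does not increase the degree in any variable, and $D(x_u - x_v) = 0$.

\subsection{A signed count of colorings}
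Let $\mathcal P_0$ be the space of polynomials of degree at most $k-1$ in each variable. Order the vertices within each block, and let
$$
W = \prod_{B} \ \prod_{u, v \in B,\ u < v} (x_v - x_u) \in \mathcal P_0
$$
be the product of the Vandermonde determinants of the blocks. For a polynomial $T$, let $\Alt T = \sum_{\pi} \sgn(\pi)\, \pi T$, where $\pi$ ranges over the permutations of the variables that preserve every block.

Consider a monomial in $\mathcal P_0$. If two variables of one block have the same exponent, then $\Alt$ maps the monomial to zero. Otherwise its exponents on each block are $0, 1, \dots, k-1$ in some order, and $\Alt$ maps it to $\pm W$. So there is a linear functional $\Lambda: \mathcal P_0 \rightarrow \F_p$ defined by
$$
\Alt T = \Lambda(T)\, W.
$$

\begin{proposition}
\label{lambda-prop}
The functional $\Lambda$ has the following properties:
\begin{enumerate}
\item $\Lambda(W) \neq 0$.
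\item $\Lambda(DT) = 0$ for every $T \in \mathcal P_0$.
\item If some $T \in \mathcal P_0$ is divisible by $\prod_{uv \in E(H)} (x_u - x_v)$ and has $\Lambda(T) \neq 0$, then $H$ has a strong $k$-coloring.
\end{enumerate}
\end{proposition}
\begin{proof}
If there are $m$ blocks, then $\Lambda(W) = (k!)^m$, which is nonzero since $k < p$. This proves (1).

The operator $D$ commutes with $\Alt$, and $DW = 0$. So $\Lambda(DT) W = D(\Lambda(T) W) = 0$, which proves (2).

For (3), choose a point $\xi$ at which the variables of each block take the values $1, \dots, p-1$ in some order. Then $(\Alt T)(\xi) = \Lambda(T) W(\xi) \neq 0$. Hence $T$ is nonzero at some point obtained from $\xi$ by permuting coordinates within blocks. At that point $x_u \neq x_v$ for every edge $uv$, so it is a strong $k$-coloring.
\end{proof}

We will start from $T = W$ and make $T$ divisible by one edge factor at a time. At each step we change $T$ only by an element of the image of $D$, so that $\Lambda(T)$ stays the same.

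\subsection{Adding one edge}
We single out two variables $x, y$, and denote the others collectively by $z$. Let $\mathcal U$ be the space of polynomials in $z$ obeying some given upper bound on the degree in each variable. Note that $D \mathcal U \subseteq \mathcal U$. We write $\mathcal U[x]$ and $\mathcal U[x,y]$ for the polynomials with coefficients in $\mathcal U$, and we suppress $z$ from the notation. Substituting $y = x$ commutes with $D$.

\begin{proposition}
\label{free-prop}
Suppose that $R \in \mathcal U[x]$ has $\deg_x R < p$ and $DR = 0$. Then $R = D^{p-1} S$ for some $S \in \mathcal U[x]$ with $\deg_x S < p$.
\end{proposition}
\begin{proof}
Let $S = -x^{p-1} R(0)$. At $x = 0$, the polynomial $D^{p-1} S$ equals $-(p-1)!\, R(0) = R(0)$. So we may write $R - D^{p-1} S = \sum_{i<p} x^i R_i$ with $R_i \in \mathcal U$ and $R_0 = 0$. This difference is annihilated by $D$. Therefore $(i+1) R_{i+1} = -D R_i$ for $0 \leq i \leq p-2$, and all the $R_i$ vanish.
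\end{proof}

\begin{proposition}
\label{interp-prop}
Let $1 \leq c < p$, and let $I \subseteq \{0, \dots, p-1\}$ have size $c$. For any values $\gamma_i \in \F_p$, $i \in I$, there is a homogeneous polynomial $\Phi(X,Y)$ of degree $c$ such that the coefficient of $X^i Y^{p-i}$ in $(X+Y)^{p-c} \Phi(X,Y)$ is $\gamma_i$ for all $i \in I$.
\end{proposition}
\begin{proof}
For a polynomial $g(X)$ of degree less than $c$, write $h = (1+X)^{p-c} g = \sum_{i<p} h_i X^i$. We claim that the linear map $g \mapsto (h_i)_{i \in I}$ is injective.

Suppose that $h_i = 0$ for all $i \in I$. Since $(1+X)^{p-c}$ divides $h$, the polynomial $(X \frac{d}{dX})^s h$ vanishes at $-1$ for $0 \leq s < p-c$. That is,
$$
\sum_{0 \leq i < p,\ i \notin I} (-1)^i h_i \, i^s = 0 \qquad \text{for } s = 0, \dots, p-c-1.
$$
This is a Vandermonde system on $p-c$ distinct elements of $\F_p$. So $h = 0$, and hence $g = 0$.

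The map is therefore a bijection between spaces of dimension $c$. Take the $g$ which is mapped to $(\gamma_i)$, and set $\Phi = Y^c g(X/Y)$.
\end{proof}

\begin{proposition}
\label{edge-prop}
Let $a, b \leq p-1$ be integers with $a + b \geq p+1$. Suppose that $P \in \mathcal U[x,y]$ has $\deg_x P < a$, $\deg_y P < b$ and $DP = 0$. Then there is $Q \in \mathcal U[x,y]$ with $\deg_x Q < a$ and $\deg_y Q < b$, such that $x - y$ divides $P - D^{p-1} Q$.

\textbf{Expository remark:} The case $a+b = p+1$ is the one to keep in mind. There $P(x,x)$ has degree less than $p$ in $x$, and Proposition~\ref{free-prop} applies to it directly. Proposition~\ref{interp-prop} is needed only for the terms of degree at least $p$ which appear when $a+b$ is larger.
\end{proposition}
\begin{proof}
Let $c = a+b-1-p$, so that $0 \leq c < p$. The polynomial $r(x) = P(x,x)$ has degree at most $a+b-2 = p+c-1$ in $x$. Write
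$$
r = r_0 + x^p r_1, \qquad \deg_x r_0 < p, \qquad \deg_x r_1 < c,
$$
where $r_1 = 0$ if $c = 0$. Since $Dr = 0$ and $D x^p = 0$, comparing powers of $x$ gives $D r_0 = 0$. By Proposition~\ref{free-prop}, we have $r_0 = D^{p-1} S_0$ for some $S_0 \in \mathcal U[x]$ with $\deg_x S_0 < p$.

We claim that also $r_1 = D^{p-1} S_1$ for some $S_1 \in \mathcal U[x]$ with $\deg_x S_1 < c$. If $c = 0$ we take $S_1 = 0$, so suppose $c \geq 1$. Let $I = \{p-b+1, \dots, a-1\}$, a set of $c$ integers between $1$ and $p-1$. The operator $\partial_x^i \partial_y^{p-i}$ annihilates $P$ unless $i \in I$.

We compute the coefficient of $t^p$ in $P(x+t,x+t)$ in two ways. First, this polynomial equals $r_0(x+t) + (x^p + t^p) r_1(x+t)$, so the coefficient is $r_1(x)$. Second, Taylor's formula is valid for $P$, because its degrees in $x$ and $y$ are less than $p$. Thus
\begin{equation}
\label{taylor-eqn}
r_1(x) = \sum_{i \in I} \frac{(\partial_x^i \partial_y^{p-i} P)(x,x)}{i!\,(p-i)!}.
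\end{equation}

Take $\Phi$ from Proposition~\ref{interp-prop} with $\gamma_i = 1/(i!\,(p-i)!)$, and define
$$
R(x) = \bigl( \Phi(\partial_x, \partial_y) P \bigr)(x,x) \in \mathcal U[x].
$$
Then $\deg_x R \leq a+b-2-c = p-1$ and $DR = 0$. So $R = D^{p-1} S$ with $\deg_x S < p$, by Proposition~\ref{free-prop}. By the chain rule and (\ref{taylor-eqn}),
$$
\partial_x^{p-c} R = \bigl( (\partial_x + \partial_y)^{p-c} \, \Phi(\partial_x, \partial_y) P \bigr)(x,x) = r_1.
$$
Hence $S_1 = \partial_x^{p-c} S$ proves the claim.

We now have $r = D^{p-1}(S_0 + x^p S_1)$, where $S_0 + x^p S_1$ has degree at most $a+b-2$ in $x$. Every integer from $0$ to $a+b-2$ can be written as $i+j$ with $0 \leq i < a$ and $0 \leq j < b$. So there is $Q \in \mathcal U[x,y]$, obeying the required degree bounds, with $Q(x,x) = S_0 + x^p S_1$. Then $P - D^{p-1} Q$ vanishes on substituting $y = x$, as desired.
\end{proof}

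We can now prove the first key lemma.

\begin{proof}[Proof of Lemma~\ref{prime-lemma}]
List the edges of $H$ as $e_1, \dots, e_m$, in the \emph{reverse} of the order in which they are deleted. Write $e_j = u_j v_j$, and let $d_j(v)$ be the number of edges among $e_1, \dots, e_j$ which contain $v$. Then
$$
d_j(u_j) + d_j(v_j) \leq k.
$$
Let $F_j = \prod_{i \leq j} (x_{u_i} - x_{v_i})$. Let $\mathcal P_j$ be the space of polynomials whose degree in each $x_v$ is at most $k-1-d_j(v)$. Observe that $F_j \mathcal P_j \subseteq \mathcal P_0$ and $D F_j = 0$.

We show by induction on $j$ that there is $P_j \in \mathcal P_j$ with
$$
D P_j = 0 \qquad \text{and} \qquad \Lambda(F_j P_j) = \Lambda(W).
$$
For $j = 0$ we take $P_0 = W$. For the induction step, write $e_j = uv$, and set $a = k - d_{j-1}(u)$ and $b = k - d_{j-1}(v)$. Then $a, b \leq p-1$, and
$$
a + b = 2k + 2 - d_j(u) - d_j(v) \geq k + 2 = p+1.
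$$
So Proposition~\ref{edge-prop} gives $Q \in \mathcal P_{j-1}$ and a polynomial $P_j$ such that
$$
P_{j-1} - D^{p-1} Q = (x_u - x_v) P_j.
$$
The left side lies in $\mathcal P_{j-1}$, so $P_j \in \mathcal P_j$. The left side is also annihilated by $D$, so $(x_u - x_v) D P_j = 0$ and hence $D P_j = 0$. Finally,
$$
F_j P_j = F_{j-1} P_{j-1} - D \bigl( F_{j-1} D^{p-2} Q \bigr),
$$
where $F_{j-1} D^{p-2} Q \in \mathcal P_0$. By Proposition~\ref{lambda-prop}(2), we get $\Lambda(F_j P_j) = \Lambda(F_{j-1} P_{j-1})$. This completes the induction.

The lemma now follows from parts (1) and (3) of Proposition~\ref{lambda-prop}, with $T = F_m P_m$.
\end{proof}

\section{Rounding within the blocks}
\label{round-sec}
We use the following form of the Koml\'{o}s conjecture. A complete proof is given in Appendix~\ref{komlos-sec}.

\begin{theorem}[\cite{gfl,kl}]
\label{komlos-thm}
For any vectors $a_1, \dots, a_n \in \R^d$ with $\|a_i\|_2 \leq 1$, there are signs $\epsilon_i \in \{-1,1\}$ such that $\| \sum_i \epsilon_i a_i \|_{\infty} \leq 36$.
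\end{theorem}

From this we obtain balanced partitions which divide a given family of sets almost proportionally, with a separate tolerance for each set.

\begin{proposition}
\label{round-prop}
Let $V$ be partitioned into blocks of size $k = k_1+k_2+k_3$. Let $\mathcal R$ be a finite family of subsets of $V$, with repetitions allowed, and let each member $R$ have a tolerance $\tau_R > 0$. Suppose that
$$
\sum_{R \in \mathcal R:\ v \in R} \tau_R^{-2} \leq 1 \qquad \text{for every } v \in V.
$$
Then there is a balanced partition such that $\bigl| |R \cap V_i| - \alpha_i |R| \bigr| \leq 150\, \tau_R$ for all $R \in \mathcal R$ and all $i$.
\end{proposition}
\begin{proof}
Let $a_v \in \R^{\mathcal R}$ have entry $1/\tau_R$ if $v \in R$, and entry zero otherwise. So $\|a_v\|_2 \leq 1$. For $U \subseteq V$, write $a(U) = \sum_{v \in U} a_v$.

Suppose that $U$ has exactly $n \geq 1$ vertices in each block, and let $0 \leq n' \leq n$ be an integer. We claim that some $U' \subseteq U$ has exactly $n'$ vertices in each block and satisfies
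\begin{equation}
\label{round-eqn}
\bigl\| a(U') - \tfrac{n'}{n}\, a(U) \bigr\|_{\infty} \leq 73.
\end{equation}

Choose a positive integer $h_0$ with $2^{h_0} \geq |V|$. For each $v \in U$, round $n'/n$ up or down to a multiple $y_v$ of $2^{-h_0}$, in such a way that the $y_v$ sum to $n'$ in each block. Then $\sum_v y_v a_v$ is within $\ell_\infty$-distance $1$ of $\frac{n'}{n} a(U)$.

Now, for $h = h_0, \dots, 1$, do the following. At the start of this stage, all $y_v$ are multiples of $2^{-h}$ in $[0,1]$, and they sum to $n'$ in each block. So each block has an even number of vertices for which $2^h y_v$ is odd. Pair up these vertices within their blocks. Apply Theorem~\ref{komlos-thm} to the vectors $(a_v - a_w)/2$, one for each pair $(v,w)$. If the pair receives the sign $\epsilon$, add $\epsilon 2^{-h}$ to $y_v$ and subtract it from $y_w$.

This preserves the block sums, keeps all values in $[0,1]$, and makes them multiples of $2^{-(h-1)}$. It moves $\sum_v y_v a_v$ by at most $72 \cdot 2^{-h}$. After the last stage, $y$ is the indicator vector of a set $U'$ satisfying (\ref{round-eqn}). Note that $U - U'$ satisfies the same bound, with $n - n'$ in place of $n'$.

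Apply the claim to $V$ to obtain $V_1$. Then apply it to $V - V_1$ to obtain $V_2$ and its complement $V_3$. By the triangle inequality, $\|a(V_i) - \alpha_i a(V)\|_\infty \leq 146$ for each $i$. The coordinate indexed by $R$ gives the result.
\end{proof}

\section{Splitting the graph}
\label{split-sec}
In this section we prove Lemma~\ref{split-lemma}. The argument has three phases.
\begin{enumerate}
\item We order the vertices of $G$. Edges will be deleted in the order of their \emph{later} endpoints.
\item We list the sets whose intersections with $V_i$ govern the degrees during this process, and balance them by Proposition~\ref{round-prop}.
\item We check the degree-sum of each edge at the moment of its deletion.
\end{enumerate}
The vertex order and the sets depend only on $G$. Thus they are fixed before the partition is chosen.

\subsection{Ordering the vertices}
We choose the vertices one at a time. At each step we take an unchosen vertex with the largest number of already chosen neighbors, breaking ties arbitrarily. We write $u < w$ if $u$ is chosen before $w$. Let $\ell(w)$ be the number of earlier neighbors of $w$.

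\begin{proposition}
\label{order-prop}
If $u$ is the $j$th earlier neighbor of $w$, then $\ell(u) \geq j-1$.
\end{proposition}
\begin{proof}
When $u$ was chosen, the vertex $w$ was also available and had $j-1$ chosen neighbors.
\end{proof}

For $0 \leq m \leq d(u)$, let $N_m(u)$ be the set of neighbors of $u$ other than the first $m$. In particular, $N_{\ell(u)}(u)$ is the set of later neighbors of $u$. For an edge $uw$ with $u < w$, define
$$
\sigma(u,w) = \text{the number of neighbors of $u$ which precede $w$}.
$$
We will use three immediate facts about this quantity:
\begin{enumerate}
\item[(S1)] $\ell(u) \leq \sigma(u,w) < d(u)$.
\item[(S2)] $N_{\sigma(u,w)}(u)$ consists of $w$ and the neighbors of $u$ which come after $w$.
\item[(S3)] For fixed $u$, different later neighbors $w$ give different values of $\sigma(u,w)$.
\end{enumerate}

\begin{definition}[Light neighbors]
An earlier neighbor $u$ of $w$ is \emph{light} for $w$ if $\sigma(u,w) \leq 10\, \ell(w)$. We denote the set of light neighbors of $w$ by $L(w)$.
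\end{definition}

\smallskip \noindent \textbf{Expository remark:} We would like to balance the whole set of earlier neighbors of each vertex $w$. These sets can overlap too heavily for Proposition~\ref{round-prop}, since a single vertex $u$ may have many later neighbors $w$ for which $\ell(w)$ is small. But by the time most of these $w$ are reached, $u$ has already lost so many edges that $uw$ can be deleted in any case. So only the light neighbors need to be balanced.

\subsection{The sets to be balanced}
\begin{proposition}
\label{sets-prop}
Suppose that $\alpha_1, \alpha_2, \alpha_3 \geq 1/4$. There is a balanced partition such that the following hold for each $i$ and all vertices $u, w$:
\begin{align}
|N_{\ell(w)}(w) \cap V_i| &\leq \alpha_i \bigl( d(w) - \ell(w) \bigr) + \frac{\ell(w) + M}{100}, \label{later-eqn} \\
|L(w) \cap V_i| &\leq \alpha_i \ell(w) + \frac{\ell(w) + M}{100}, \label{light-eqn} \\
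|N_{\sigma}(u) \cap V_i| &\leq \alpha_i d(u) + M - \frac{\sigma}{10} \qquad \text{whenever } \ell(u) \leq \sigma \leq d(u). \label{tail-eqn}
\end{align}
\end{proposition}
\begin{proof}
We form a family $\mathcal R$ with two types of sets, and give each set $R$ a \emph{scale} $s_R$.
\begin{enumerate}
\item For each vertex $u$ and each integer $h \geq 0$, let $m = 2^h(\ell(u)+M) - M$. If $m \leq d(u)$, include the set $N_m(u)$, with scale $m + M = 2^h(\ell(u)+M)$.
\item For each vertex $w$, include the set $L(w)$, with scale $\ell(w) + M$.
\end{enumerate}

Fix a vertex $v$. We bound the sum of $s_R^{-2}$ over the sets containing $v$. In a set of the first type we have $m \geq \ell(u)$, so it can contain $v$ only if $u$ is an earlier neighbor of $v$. By Proposition~\ref{order-prop}, the sets of this type contribute at most
$$
\sum_{j \geq 1} \sum_{h \geq 0} \frac{4^{-h}}{(j-1+M)^2} \leq \frac{4}{3} \cdot \frac{1}{M-1} \leq \frac{2}{M}.
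$$
If $v \in L(w)$, then $w$ is a later neighbor of $v$ and $\ell(w) \geq \sigma(v,w)/10$. By (S3), the sets of the second type contribute at most
$$
\sum_{\sigma \geq 0} \frac{1}{(\sigma/10 + M)^2} \leq \frac{1}{M^2} + \frac{10}{M} \leq \frac{11}{M}.
$$
The total is at most $13/M \leq 15000^{-2}$. So Proposition~\ref{round-prop} applies with $\tau_R = s_R/15000$. It gives a balanced partition with
\begin{equation}
\label{scale-eqn}
|R \cap V_i| \leq \alpha_i |R| + s_R/100 \qquad \text{for all } R \in \mathcal R \text{ and all } i.
\end{equation}

Inequality (\ref{later-eqn}) is (\ref{scale-eqn}) for the first type with $h = 0$. Inequality (\ref{light-eqn}) is (\ref{scale-eqn}) for the second type, together with $|L(w)| \leq \ell(w)$.

For (\ref{tail-eqn}), take the largest $h \geq 0$ for which $m = 2^h(\ell(u)+M) - M$ is at most $\sigma$. Then $N_\sigma(u) \subseteq N_m(u)$. By maximality of $h$, the scale $s = m+M$ satisfies $2s > \sigma + M$. Hence
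$$
|N_\sigma(u) \cap V_i| \leq \alpha_i (d(u) - m) + \frac{s}{100} = \alpha_i d(u) + \alpha_i M - \Bigl( \alpha_i - \frac{1}{100} \Bigr) s \leq \alpha_i d(u) + M - 0.12\, \sigma,
$$
which is stronger than (\ref{tail-eqn}).
\end{proof}

\subsection{Peeling the parts}
We now have everything needed for the second key lemma.

\begin{proof}[Proof of Lemma~\ref{split-lemma}]
Take the partition from Proposition~\ref{sets-prop}. Fix $i$, and write $\alpha = \alpha_i$ and $\theta = \theta(G)$. We process the vertices $w \in V_i$ in increasing order. To process $w$, we delete all edges of $G[V_i]$ between $w$ and its earlier neighbors, in an order specified below. This deletes every edge of $G[V_i]$ exactly once.

Fix $w$, and write $\ell = \ell(w)$. Consider an earlier neighbor $u \in V_i$, just before the edge $uw$ is deleted. All edges from $u$ to vertices preceding $w$ are already gone. By (S1), (S2) and (\ref{tail-eqn}), the current degree of $u$ is at most
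$$
\alpha d(u) + M - \sigma(u,w)/10.
$$
Suppose that at this moment $w$ still has $j$ edges to earlier vertices, including $uw$. By (\ref{later-eqn}), the current degree of $w$ is at most $\alpha(d(w) - \ell) + (\ell+M)/100 + j$. Since $d(u) + d(w) \leq \theta$, the current degree-sum of $uw$ is at most $\alpha \theta + M + X$, where
$$
X = j - \frac{\sigma(u,w)}{10} - \alpha \ell + \frac{\ell+M}{100}.
$$
It remains to order the edges so that we always have $X \leq M$.

First delete the edges to the earlier neighbors which are not light, in any order. For these we have $j \leq \ell$ and $\sigma(u,w) > 10 \ell$. So
$$
X \leq -\alpha \ell + \frac{\ell + M}{100} \leq M.
$$

Next, let $u_1 < \dots < u_r$ be the vertices of $L(w) \cap V_i$. Delete their edges to $w$ in the order $u_r, u_{r-1}, \dots, u_1$. Just before $u_j w$ is deleted, $w$ has exactly $j$ edges to earlier vertices. At least $j-1$ neighbors of $w$ precede $u_j$, so (S1) and Proposition~\ref{order-prop} give $\sigma(u_j,w) \geq \ell(u_j) \geq j-1$. Also, (\ref{light-eqn}) gives $j \leq r \leq \alpha \ell + (\ell+M)/100$. Therefore
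\begin{align*}
X &\leq 0.1 + 0.9\, j - \alpha \ell + 0.01 (\ell+M) \\
&\leq 0.1 - 0.1\, \alpha \ell + 0.019 (\ell + M) \\
&\leq 0.1 + 0.019 M \qquad \text{as } 0.1\, \alpha \geq 0.025.
\end{align*}
This is at most $M$. So $G[V_i]$ is $(\alpha \theta + 2M)$-peelable.
\end{proof}

\section{The strong chromatic number}
\label{main-sec}
The last ingredient is Vinogradov's three-primes theorem with summands of comparable size. The first result of this kind is due to Haselgrove \cite{haselgrove}. We quote a special case of the theorem of Matom\"{a}ki, Maynard \& Shao.

\begin{theorem}[\cite{mms}]
\label{primes-thm}
Every sufficiently large odd integer $n$ can be written as $n = p_1 + p_2 + p_3$, where the $p_i$ are primes with $|p_i - n/3| \leq n^{0.6}$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main-thm}]
Apply Theorem~\ref{primes-thm} with $n = k+3$. It gives a constant $k_0$ such that every even $k \geq k_0$ can be written as
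$$
k = k_1 + k_2 + k_3, \qquad k_i \geq k/4, \qquad k_i + 1 \text{ an odd prime}.
$$
Let $C_0 = \max(k_0, 8M)$ and $C = C_0 + 1$. We may assume that all blocks have size exactly $k$, since adding isolated vertices does not change $\theta(G)$.

Suppose first that $k$ is even and $k \geq \theta(G) + C_0$. Take the balanced partition given by Lemma~\ref{split-lemma}. Since $\alpha_i \geq 1/4$, we have
$$
\alpha_i \theta(G) + 2M \leq \alpha_i (k - 8M) + 2M \leq k_i.
$$
So $G[V_i]$ is $k_i$-peelable, and the sets $B \cap V_i$ partition it into blocks of size $k_i$. By Lemma~\ref{prime-lemma}, it has a strong $k_i$-coloring. Using disjoint palettes for the three parts gives a strong $k$-coloring of $G$.

Now suppose that $k$ is odd and $k \geq \theta(G) + C$. Deleting vertices does not increase the Ore-degree. Delete one vertex from each block, and apply the even case with $k-1$ colors. Any color class $I$ is an independent transversal of the original blocks. Now apply the even case to $G - I$, and give $I$ the remaining color.
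\end{proof}

We record two applications. The first shows that the sharp behavior persists for unbalanced bipartite graphs, where $2\Delta$ can overestimate the answer by nearly a factor of two.

\begin{corollary}
Let $a, b \geq 1$. Among bipartite graphs with degrees at most $a$ on one side and at most $b$ on the other, the largest strong chromatic number lies between $a+b$ and $a+b+C$.
\end{corollary}
\begin{proof}
These graphs have Ore-degree at most $a+b$, and they include $K_{b,a}$.
\end{proof}

The second gives colorings which are equitable on many sets at once.

\begin{corollary}
Let $U_1, \dots, U_m$ be disjoint sets of vertices of $G$, of arbitrary sizes, and let $k \geq \theta(G) + C$. Then $G$ has a proper $k$-coloring in which, for every $j$, each color appears $\lfloor |U_j|/k \rfloor$ or $\lceil |U_j|/k \rceil$ times in $U_j$.
\end{corollary}
\begin{proof}
Cut each $U_j$ into blocks of size $k$ and at most one smaller block. Put all other vertices into singleton blocks, and apply Theorem~\ref{main-thm}.
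\end{proof}

\section{Conclusion}
\label{conclusion-sec}
Theorem~\ref{main-thm} determines the largest strong chromatic number of a graph of maximum degree $\Delta$ to within an additive constant. Removing the constant is the main remaining problem. The algebraic half of our proof is exact, so for large even $k$ the entire loss comes from the splitting. Here an error of a single vertex can matter: a part containing $K_{a,b}$ with $a + b = k_i + 1$ is not $k_i$-peelable. A better constant in Theorem~\ref{komlos-thm} would therefore not be enough. It would be enough to prove Lemma~\ref{prime-lemma} for every $k$, and we know of no counterexample to that statement.

The second problem is algorithmic. Lemma~\ref{prime-lemma} shows that a signed sum with exponentially many terms is nonzero, but gives no efficient way to find a nonzero term. It would be very interesting to have a polynomial-time algorithm, perhaps a local search in the spirit of \cite{hs}, which finds a strong coloring with $2\Delta + O(1)$ colors.

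\appendix

\section{Vector balancing}
\label{komlos-sec}
We prove Theorem~\ref{komlos-thm}. The argument is that of Karingula \& Lovett \cite{kl}, which builds on \cite{gfl}. We phrase it in terms of densities.

We equip $\Omega_j = \R^d \times \{0,1\}^j \subseteq \R^{d+j}$ with the product of Lebesgue measure and counting measure. Vectors of $\R^d$ are identified with vectors of $\R^{d+j}$ whose last $j$ coordinates are zero. For a Borel probability density $f$ on $\Omega_j$ with bounded support, let $\mu(f)$ be its mean. For $u \in \R^d$, let
$$
\delta_f(u) = \int |f(z+u) - f(z)| \, dz.
$$

\begin{proposition}
\label{shift-prop}
Suppose that $a_1, \dots, a_n \in \R^d$ satisfy $\delta_f(6 a_i) \leq 2/3$ for all $i$. Then there are signs $\epsilon_i$ such that
$$
\mu(f) + \sum_i \epsilon_i a_i \in \conv \{ z : f(z) > 0 \}.
$$
\end{proposition}
\begin{proof}
We use induction on $n$, for all $j$ simultaneously. The case $n = 0$ is the standard fact that the mean of a distribution concentrated on a bounded subset of Euclidean space lies in the convex hull of that subset.

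For $n \geq 1$, let $v = 3 a_n$, and define a density $g$ on $\Omega_{j+1}$ by
$$
g(z,0) = \tfrac12 \max \bigl( f(z+v), f(z-v) \bigr), \qquad g(z,1) = \tfrac12 \min \bigl( f(z+v), f(z-v) \bigr).
$$
It has total mass one and mean $(\mu(f), \beta)$, where
$$
\beta = \int g(z,1) \, dz = \tfrac12 \bigl( 1 - \tfrac12 \delta_f(2v) \bigr) \geq \tfrac13.
$$
Sorting pairs of real numbers does not increase their $\ell_1$-distance. Hence $\delta_g(u) \leq \delta_f(u)$ for every $u \in \R^d$.

By the induction hypothesis, there are signs $\epsilon_1, \dots, \epsilon_{n-1}$ such that, writing $y = \mu(f) + \sum_{i<n} \epsilon_i a_i$, we have a finite convex combination
$$
(y, \beta) = \sum_s \lambda_s (z_s, b_s) \qquad \text{with } g(z_s,b_s) > 0.
$$
The terms with $b_s = 1$ have total weight $\beta$. For these, $f$ is positive at both points $z_s \pm v$. For each term with $b_s = 0$, choose a sign $\eta_s$ with $f(z_s + \eta_s v) > 0$. Let $\gamma = \sum_{s:\, b_s = 0} \lambda_s \eta_s$, so that $|\gamma| \leq 1 - \beta$.

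Then $y + t v \in \conv\{f > 0\}$ for every $t \in [\gamma - \beta, \gamma + \beta]$. This is a closed subinterval of $[-1,1]$ of length at least $2/3$, so it contains $1/3$ or $-1/3$. Since $v/3 = a_n$, this gives the sign $\epsilon_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{komlos-thm}]
Let $\phi(t) = \max(6 - |t|, 0)/12$. Then $\int \phi^2 = 1$, $\int \phi \phi' = 0$ and $\int (\phi')^2 = 1/12$. Let $\psi(z) = \prod_{r=1}^d \phi(z_r)$. Then $f = \psi^2$ is a probability density on $[-6,6]^d$ with mean zero.

The partial derivatives of $\psi$ are orthogonal in $L^2$, and each has squared norm $1/12$. So the derivative of $\psi$ in the direction $u$ has $L^2$-norm $\|u\|_2/\sqrt{12}$. By the Cauchy--Schwarz inequality,
$$
\delta_f(u) \leq \| \psi(\cdot + u) - \psi \|_2 \, \| \psi(\cdot + u) + \psi \|_2 \leq \frac{2 \|u\|_2}{\sqrt{12}}.
$$
This is less than $2/3$ when $\|u\|_2 \leq 1$. Applying Proposition~\ref{shift-prop} to the vectors $a_i/6$ gives signs with $\sum_i \epsilon_i a_i / 6 \in [-6,6]^d$.
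\end{proof}

\begin{thebibliography}{99}

\bibitem{abz} R. Aharoni, E. Berger and R. Ziv. Independent systems of representatives in weighted graphs. \emph{Combinatorica} 27 (2007), 253--267.

\bibitem{alon} N. Alon. The strong chromatic number of a graph. \emph{Random Structures \& Algorithms} 3 (1992), 1--7.

\bibitem{at} N. Alon and M. Tarsi. Colorings and orientations of graphs. \emph{Combinatorica} 12 (1992), 125--134.

\bibitem{am} M. Axenovich and R. Martin. On the strong chromatic number of graphs. \emph{SIAM J. Discrete Math.} 20 (2006), 741--747.

\bibitem{drisko} A. A. Drisko. On the number of even and odd Latin squares of order $p+1$. \emph{Adv. Math.} 128 (1997), 20--35.

\bibitem{fellows} M. R. Fellows. Transversals of vertex partitions in graphs. \emph{SIAM J. Discrete Math.} 3 (1990), 206--215.

\bibitem{fs} H. Fleischner and M. Stiebitz. A solution to a colouring problem of P. Erd\H{o}s. \emph{Discrete Math.} 101 (1992), 39--48.

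\bibitem{gk} S. Gelfand and D. Kazhdan. Examples of tensor categories. \emph{Invent. Math.} 109 (1992), 595--617.

\bibitem{glynn} D. G. Glynn. The conjectures of Alon--Tarsi and Rota in dimension prime minus one. \emph{SIAM J. Discrete Math.} 24 (2010), 394--399.

\bibitem{ghh} A. Graf, D. G. Harris and P. Haxell. Algorithms for weighted independent transversals and strong colouring. \emph{ACM Trans. Algorithms} 18 (2022).

\bibitem{gfl} S. Guo, E. X. Fang and J. Lu. Vector balancing via directional total variation. Preprint, 2026.

\bibitem{hs} D. G. Harris and A. Srinivasan. A constructive algorithm for the Lov\'{a}sz Local Lemma on permutations. \emph{Proc. SODA} 2014; extended version on arXiv, 2016.

\bibitem{haselgrove} C. B. Haselgrove. Some theorems in the analytic theory of numbers. \emph{J. London Math. Soc.} 26 (1951), 273--277.

\bibitem{haxell2001} P. E. Haxell. A note on vertex list colouring. \emph{Combin. Probab. Comput.} 10 (2001), 345--347.

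\bibitem{haxell2004} P. E. Haxell. On the strong chromatic number. \emph{Combin. Probab. Comput.} 13 (2004), 857--865.

\bibitem{haxell2008} P. E. Haxell. An improved bound for the strong chromatic number. \emph{J. Graph Theory} 58 (2008), 148--158.

\bibitem{kl} S. R. Karingula and S. Lovett. An elementary proof of the Koml\'{o}s conjecture. Preprint, 2026.

\bibitem{ls} A. Lo and N. Sanhueza-Matamala. An asymptotic bound for the strong chromatic number. \emph{Combin. Probab. Comput.} 28 (2019), 768--776.

\bibitem{lsv} L. Lov\'{a}sz, J. Spencer and K. Vesztergombi. Discrepancy of set-systems and matrices. \emph{European J. Combin.} 7 (1986), 151--160.

\bibitem{mms} K. Matom\"{a}ki, J. Maynard and X. Shao. Vinogradov's theorem with almost equal summands. \emph{Proc. London Math. Soc.} 115 (2017), 323--347.

\bibitem{ty} R. E. Tarjan and M. Yannakakis. Simple linear-time algorithms to test chordality of graphs, test acyclicity of hypergraphs, and selectively reduce acyclic hypergraphs. \emph{SIAM J. Comput.} 13 (1984), 566--579.

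\end{thebibliography}

\end{document}
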